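# Traces of periodic braids in Hecke algebras of complex reflection groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miller showed, assuming conjectures, that the canonical trace on the one-parameter Hecke algebra of a spetsial reflection group sends coprime powers of a Coxeter braid to rational $q$-Catalan numbers. We evaluate the canonical trace on every periodic braid, for every finite complex reflection group, with all parameters independent. The answer is a quotient of two determinants built from the ordinary character table. It follows from a vanishing theorem, which also gives a uniform formula for all Schur elements. We deduce Miller's formula unconditionally, extend its factorization to all regular numbers, and obtain new closed formulas. The proofs use no Fourier transform and no computer calculation.

## 1. Introduction

### 1.1. Notation

Let $W\subset U(V)$ be a finite complex reflection group, with $\dim V=n$. The Hermitian product is linear in the first variable. Put $\mathbf e(x)=e^{2\pi i x}$.

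For a reflecting hyperplane $H=\ker\alpha_H$, let $W_H$ be its pointwise stabilizer, $e_H=|W_H|$, and $s_H\in W_H$ the element of determinant $\mathbf e(1/e_H)$. Let $V^\circ$ be the complement of the hyperplanes, $B=\pi_1(V^\circ/W)$ the braid group, and $\boldsymbol\pi\in B$ the full twist. A braid $\beta$ is *periodic of slope $m/d$* if $\beta^d=\boldsymbol\pi^m$, where $d\ge1$ and $m\in\mathbb Z$.

Let $R=\mathbb Z[u_{H,j}^{\pm1}]$, where $0\le j<e_H$ and $u_{H,j}$ depends only on $j$ and the orbit of $H$. The generic Hecke algebra $\mathcal H$ is the quotient of $RB$ by the relations $\prod_j(\mathbf s_H-u_{H,j})=0$ for braid reflections $\mathbf s_H$. It is free of rank $|W|$ by the BMR freeness theorem (see [CCPP, §2.2] for attributions).

The *canonical trace* is the linear form $\tau:\mathcal H\to R$ with the following properties. At most one such form exists [BMM, Prop. 2.2].

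* **(T1)** $\tau(ab)=\tau(ba)$, and the Gram determinant of this bilinear form is a unit of $R$.
* **(T2)** At $u_{H,j}=\mathbf e(j/e_H)$, the form $\tau$ becomes the coefficient of $1$ on the group algebra.
* **(T3)** $\tau(b^{-1})^\vee=\tau(b\boldsymbol\pi)/\tau(\boldsymbol\pi)$ for $b\in B$, where $\vee$ inverts every $u_{H,j}$.

We use complex coordinates $k=(k_{H,j})$, with $u_{H,j}=\mathbf e(j/e_H+k_{H,j})$, and write $\mathcal H_k$ for the specialized algebra. Each $\chi\in\operatorname{Irr}W$ deforms to a character $\chi_k$ of $\mathcal H_k$. The Schur elements $S_\chi$ are defined by $\tau=\sum_\chi\chi_k/S_\chi$. They are holomorphic in $k$ and nonzero near $k=0$. Identities involving them are identities of meromorphic functions, so it suffices to prove them for small $k$.

The *one-parameter specialization* is $k_{H,0}=\kappa$ and $k_{H,j}=0$ for $j>0$. We then write $q^x=\mathbf e(\kappa x)$, $[a]_q=(1-q^a)/(1-q)$, and $\tau_q$ for the trace. Let $d_1\le\dots\le d_n$ be the degrees of $W$, and put $P_W=\prod_i[d_i]_q$.

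An irreducible $W$ is *spetsial* if, in this specialization, $S_{\mathbf 1}=P_W$ and $P_W/S_\chi\in\mathbb C[q]$ for all $\chi$. By [Ma, §8], these are the symmetric groups, the irreducible groups $G(m,1,n)$ and $G(m,m,n)$, and the $G_i$ with $i\in\{4,6,8,14,23,\dots,30,32,\dots,37\}$. They are well-generated, so their Coxeter number $h=d_n$ satisfies $\sum_He_H=nh$.

### 1.2. Previous results

Let $\mathbf c$ be a lift of an $\mathbf e(1/h)$-regular element with $\mathbf c^h=\boldsymbol\pi$, and let $\gcd(p,h)=1$. The formula

$$
\tau_q(\mathbf c^{-p})=q^{-np}(1-q)^n\prod_{i=1}^n\frac{[\,p+(p(d_i-1)\bmod h)\,]_q}{[d_i]_q}\tag{1}
$$

was proved for finite Coxeter groups by Galashin, Lam, Trinh and Williams [GLTW]. For Coxeter groups with equal parameters, Trinh [T] treats other periodic braids using Lusztig's Fourier transform, and Trinh and Williams [TW] give parabolic refinements.

Miller [Mi] extended (1) to spetsial groups and observed that it fails for the other well-generated groups. His proof uses computer checks for the exceptional groups and makes two assumptions:

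* The trace $\tau$ exists. Chavli, Chlouveraki, Pfeiffer and Psaromiligkos [CCPP] recently completed the proof of this, case by case and by computer.
* For $G(m,m,n)$, a Fourier transform conjectured by Lasy exists. I know of no proof of this.

### 1.3. New results

Let $\varepsilon_{H,j}\in\mathbb CW_H$ be the idempotent on which $s_H$ acts by $\mathbf e(j/e_H)$. Put

$$
a_H=e_H\sum_jk_{H,j}\,\varepsilon_{H,j},\qquad A=\sum_Ha_H,\qquad c_\chi=\frac{\chi(A)}{\chi(1)}.
$$

The element $A$ is central in $\mathbb CW$, and $c_\chi$ is an explicit linear form in $k$. For $w\in W$ and $x\in\mathbb C$, define

$$
Z_w(x)=\sum_{\chi\in\operatorname{Irr}W}\frac{\chi(w)\,\mathbf e(xc_\chi)}{S_\chi}.
$$

In Theorems A and B, the group $W$ is arbitrary and all parameters are independent.

**Theorem A.** *Let $w\in W$ and $0<\theta<1$. Then $Z_w(x)$ vanishes at $x=\theta$ to order at least $\dim\ker(w-\mathbf e(\theta))$.*

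The element $w$ need not be regular.

Choose representatives $w_1=1,w_2,\dots,w_N$ of the conjugacy classes. Put $\theta_1=0$. For $i>1$, choose $\theta_i\in(0,1)$ such that $\mathbf e(\theta_i)$ is an eigenvalue of $w_i$ on $V$. Define the square matrix

$$
M=\big(\chi(w_i)\,\mathbf e(\theta_ic_\chi)\big)_{i,\chi}.
$$

Let $M[w,x]$ be $M$ with its first row replaced by $(\chi(w)\mathbf e(xc_\chi))_\chi$.

**Theorem B.** *The determinant of $M$ is nonzero near $k=0$. If $\beta$ is periodic of slope $\nu$, with image $w\in W$, then*

$$
\tau(\beta)=\frac{\det M[w,\nu]}{\det M}.
$$

*Moreover, $(1/S_\chi)_\chi$ is the first column of $M^{-1}$.*

This covers non-spetsial groups, groups that are not well-generated, unequal parameters, and powers not coprime to $h$. For spetsial groups, the zeros in Theorem A become the factors of the Catalan number.

**Theorem C.** *Let $W$ be irreducible and spetsial. Let $\beta$ be a lift of an $\mathbf e(1/d)$-regular element with $\beta^d=\boldsymbol\pi$, and let $\gcd(p,d)=1$. Put*

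$$
\ell=nh/d,\qquad r_i=p(d_i-1)\bmod d,\qquad I=\{i:r_i\ne0\}.
$$

*(a) There is $K\in\mathbb C[q][X]$, depending on $p$ only through $p\bmod d$, with $K(0)=1$ and $\deg_XK\le\ell-|I|$, such that*

$$
\tau_q(\beta^{-p})=\frac{q^{-\ell p}}{P_W}\,K(q^p)\prod_{i\in I}(1-q^{p+r_i}).
$$

*(b) If $d=h$, then $K=1$. Thus (1) holds unconditionally for all irreducible spetsial groups, including $G(m,m,n)$.*

*(c) If $(W,d)$ is $(G_4,4)$, $(G_8,8)$, $(G_{25},9)$ or $(G_{32},24)$, then*

$$
\tau_q(\beta^{-p})=q^{-(n+1)p}(1-q)^n\Big(1+\sum_{i=1}^nq^{p+r_i}\Big)\prod_{i=1}^n\frac{[p+r_i]_q}{[d_i]_q}.
$$

If $f=\gcd(p,d)>1$, part (a) applies to $(\beta^f,d/f,p/f)$.

**Theorem D.** *Let $W=G(m,1,n)$ with $m,n\ge2$. Give the coordinate hyperplanes independent parameters $Q_0,\dots,Q_{m-1}$, and the other hyperplanes parameters $q,-1$. For $p>0$ coprime to $n$,*

$$
\tau(\mathbf c^{-p})=\frac{(1-q)^{n-1}}{[n]_q}\;[X^p]\prod_{a=0}^{n-1}\prod_{j=0}^{m-1}\frac1{1-X/(q^aQ_j)},
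$$

*where $[X^p]$ extracts the coefficient of $X^p$.*

Up to normalization, the right side is the higher-rank Catalan character appearing in [EKLS].

To prove Theorem A, we construct $\tau$ from an explicit basis of braids (Theorem 4). As a by-product, the existence of $\tau$ and the lifting conjecture [MM, Conj. 2.6] follow from the freeness theorem without case analysis. In particular, we do not use the main theorem of [CCPP].

**Sources of the methods.** The connection in §2 is the Dunkl eigenvalue system [O, DO], a deformation of the KZ connection of [BMR]. Lemma 2 is classical asymptotic integration in the style of Levinson and Hartman–Wintner. Rösler and de Jeu [RJ] applied such methods to the real Dunkl kernel. The comparison of a degree with a number of zeros in §6 resembles Douvropoulos's proof [D] of the Chapuy–Stump formula. For symmetric groups, the zeros in Theorem A are visible in the prefactor of the Mariño–Vafa formula [LLZ].

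## 2. A family of flat connections

By Steinberg's theorem, $W$ acts freely on $V^\circ$. Fix a base point $z\in V^\circ$. We write braids as pairs $(g,\gamma)$, where $g\in W$ and $\gamma$ is a homotopy class of paths in $V^\circ$ from $z$ to $gz$. Paths are concatenated from left to right, and

$$
(g,\gamma)(g',\gamma')=(gg',\gamma\cdot g\gamma').
$$

We use three facts from [BMR, §§2, 4]. Braid reflections generate $B$. Imposing $\mathbf s_H^{e_H}=1$ gives $W$. The closed form $\omega=\sum_Ha_H\,d\log\alpha_H$ satisfies $\omega\wedge\omega=0$.

Let $E$ be the left regular representation of $W$, with orthonormal basis $[g]$ and dual basis $[g]^*$. For $\xi\in V$, define

$$
\Lambda_\xi(x)[g]=\langle x,g\xi\rangle[g],\qquad \Omega_\xi=d\Lambda_\xi+\omega .
$$

We have $\Lambda_\xi(gx)=g\Lambda_\xi(x)g^{-1}$. Hence the commutator $[a_H,\Lambda_\xi(x)]$ vanishes for $x\in H$, so it is $\alpha_H(x)$ times a constant matrix. The cross terms in $\Omega_\xi\wedge\Omega_\xi$ therefore vanish. Thus $d\Omega_\xi=0$ and $\Omega_\xi\wedge\Omega_\xi=0$.

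For a path $\gamma:[0,1]\to V^\circ$, let $T_\gamma=T(1)$, where $T'=T\,\Omega_\xi(\gamma')$ and $T(0)=1$. This transport matrix depends only on the homotopy class of $\gamma$ and is entire in $k$. It satisfies $T_{\gamma\cdot\gamma'}=T_\gamma T_{\gamma'}$ and $T_{g\gamma}=gT_\gamma g^{-1}$. Hence

$$
\rho_\xi(g,\gamma)=T_\gamma\, g
$$

is a representation of $B$.

**Lemma 1.** *For all $k$ and $\xi$, the representation $\rho_\xi$ factors through $\mathcal H_k$.*

*Proof.* By analyticity we may take $k$ small. Restrict to a small disc orthogonal to $H$ at a generic point of $H$. Choose a linear coordinate $t$ on it, on which $s_H$ acts by $\zeta=\mathbf e(1/e_H)$.

The equation is $Y'=Y(a_H/t+\text{holomorphic})$. No two eigenvalues of $a_H$ differ by a nonzero integer. So there is a unique solution $t^{a_H}J(t)$ with $J$ holomorphic and $J(0)=1$. Uniqueness gives $J(\zeta t)=s_HJ(t)s_H^{-1}$. For the positive arc $\gamma$ from $t$ to $\zeta t$, it follows that

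$$
T_\gamma s_H=J(t)^{-1}\,\mathbf e(a_H/e_H)s_H\,J(t).
$$

Thus $\rho_\xi(\mathbf s_H)$ is conjugate to $\sum_ju_{H,j}\varepsilon_{H,j}$. ∎

The map $\rho_0$ takes values in $\mathbb CW$. At $k=0$ it is the standard isomorphism $\mathcal H_0\to\mathbb CW$, so it is an isomorphism for small $k$. Consequently the deformed characters are

$$
\chi_k=\chi\circ\rho_0.\tag{2}
$$

## 3. Solutions with prescribed asymptotics

**Lemma 2.** *Let $D$ be a diagonal operator on $E$ with $D[1]=0$, whose other diagonal entries have real part at least $\mu>0$. Let $N(t)$ be a continuous matrix function on $[r,\infty)$, where $r>0$. Suppose that $\|N(t)\|\le C/t$ and $[1]^*N(t)[1]=0$.*

*Then $f'=(D-N)f$ has a unique solution with $f(t)\to[1]$ as $t\to\infty$. For large $r$ it satisfies $f(r)=[1]+O(r^{-1/2})$, with constants depending only on $C$ and $\mu$.*

*Proof.* The equation is linear, so we may enlarge $r$ when proving existence and uniqueness. Assume $r\ge1$. Use subscripts $0$ and $\perp$ for the components along $[1]$ and orthogonal to it. Consider the Banach space of continuous functions with finite norm

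$$
\|f\|=\sup|f_0(t)|+\sup t^{1/2}|f_\perp(t)|.
$$

Define

$$
(Lf)(t)=\int_t^\infty(Nf_\perp)_0\,ds+\int_t^\infty e^{(t-s)D}(Nf)_\perp\,ds .
$$

The two terms are bounded by $2Ct^{-1/2}\|f\|$ and $C(\mu t)^{-1}\|f\|$. Hence $\|L\|\le C(2+\mu^{-1})r^{-1/2}$.

For large $r$, put $f=(1-L)^{-1}[1]$. This function tends to $[1]$ and satisfies the stated estimate. It solves the equation because $(Nf)_0=(Nf_\perp)_0$.

Conversely, let $f$ be a solution tending to $[1]$. Variation of constants shows that $f_\perp$ equals the second integral, so $f_\perp=O(1/t)$ and $\|f\|<\infty$. Integrating the equation for $f_0$ then gives $f=[1]+Lf$. This proves uniqueness. ∎

From now until the end of §4, take $\xi=z$ and write $\Lambda=\Lambda_z$. Put $\bar k_H=\sum_jk_{H,j}$. The operator $a_H^\circ=a_H-\bar k_H$ has zero diagonal on $E$. The form

$$
\Omega^\circ=d\Lambda+\sum_Ha_H^\circ\,d\log\alpha_H
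$$

is again flat and equivariant. Let $T^\circ$ be its transport. For $b=(g,\gamma)$ we have

$$
\rho_z(b)=\eta(b)\,T_\gamma^\circ\, g,\qquad \eta(b)=\exp\int_\gamma\sum_H\bar k_H\,d\log\alpha_H\ne0 .
$$

For $y\in V^\circ$, let $U(y)$ be the set of $x$ such that the segment $[y,x]$ lies in $V^\circ$. Equivalently,

$$
U(y)=\{x:\ \alpha_H(x)/\alpha_H(y)\notin\mathbb R_{\le0}\text{ for all }H\}.
$$

This set is open, star-shaped about $y$, and stable under positive scalars.

**Lemma 3.** *Fix any $k$. For each $g\in W$, there are a column solution $F_g$ of $dF=-\Omega^\circ F$ on $U(gz)$ and a row solution $F_g^*$ of $dF^*=F^*\Omega^\circ$ on $U(-gz)$ such that, at each point $x$ of the respective domain,*

$$
e^{r\langle x,gz\rangle}F_g(rx)\to[g],\qquad e^{-r\langle x,gz\rangle}F_g^*(rx)\to[g]^*\qquad(r\to+\infty).\tag{3}
$$

*They satisfy $F_g(x)=gF_1(g^{-1}x)$ and $F_g^*(x)=F_1^*(g^{-1}x)g^{-1}$.*

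*Proof.* By equivariance, it suffices to construct $F_1$ and $F_1^*$.

For $x\in U(z)$ and $r>0$, consider the ray $x(t)=rx+(t-r)z$, with $t\ge r$. Since $x(t)/t\in[z,x]$, the ray lies in $U(z)$, and $|\alpha_H(x(t))|\ge t\min_{[z,x]}|\alpha_H|$.

Along the ray, put $f(t)=e^{\langle x(t),z\rangle}F(x(t))$. The column equation becomes $f'=(D-N)f$, with

$$
D[g]=\langle z,z-gz\rangle[g],\qquad N(t)=\sum_Ha_H^\circ\frac{\alpha_H(z)}{\alpha_H(x(t))}.
$$

For $g\ne1$ we have $\operatorname{Re}\langle z,z-gz\rangle=\frac12|z-gz|^2>0$. So Lemma 2 applies, with $C$ and $\mu$ independent of $r$.

First take $x=z$. Since $U(z)$ is simply connected, we obtain a solution $F_1$ on $U(z)$ with $e^{\langle tz,z\rangle}F_1(tz)\to[1]$.

For fixed $y\in V$, the logarithmic terms of $\Omega^\circ$ are $O(1/t)$ on the segment $[tz,tz+y]$. Transport along that segment therefore tends to $e^{\Lambda(y)}$. Hence

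$$
e^{\langle tz+y,z\rangle}F_1(tz+y)\to e^{\langle y,z\rangle}e^{-\Lambda(y)}[1]=[1].
$$

Taking $y=r(x-z)$ shows that $F_1$ gives the distinguished solution of Lemma 2 on every ray $x(t)$. The estimate for $f(r)$ now proves (3) for $F_1$.

This argument used only flatness and the zero diagonals. It therefore applies to the flat form $d\Lambda-\sum_H(a_H^\circ)^{\mathsf T}d\log\alpha_H$, giving a solution $\widetilde F_1$. Take $F_1^*(x)=\widetilde F_1(-x)^{\mathsf T}$. ∎

## 4. The canonical trace

For $g\in W$ and $0<|\varphi|<\pi$, define a braid $b(g,\varphi)$ over $g$ as follows. Follow the arc $e^{is}z$ for $0\le s\le\pi-\varphi$, then follow the straight segment to $gz$. This path lies in $V^\circ$ exactly when

$$
\alpha_H(gz)/\alpha_H(z)\notin e^{-i\varphi}\mathbb R_{>0}\quad\text{for all }H.\tag{4}
$$

Condition (4) excludes finitely many $\varphi$, and the braid is locally constant in the remaining $\varphi$. Let $b_g$ be its value for small $\varphi>0$, and $b_g'$ its value for small $\varphi<0$. Then $b_1=1$ and $b_1'=\boldsymbol\pi$.

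We use the following homotopy twice. Following a path $\gamma$ and then rotating through an angle $\psi$ is homotopic to rotating through $\psi$ and then following $e^{i\psi}\gamma$.

The braid $b(g,\varphi)^{-1}\boldsymbol\pi$ is the segment $[z,-e^{-i\varphi}g^{-1}z]$ followed by rotation through $\pi+\varphi$. Moving the rotation to the front gives $b(g^{-1},-\varphi)$. Thus

$$
b_g^{-1}\boldsymbol\pi=b'_{g^{-1}}.\tag{5}
$$

**Theorem 4.** *For every base point $z$, the braids $b_g$ form an $R$-basis of $\mathcal H$. The coefficient of $b_1$ in this basis is the canonical trace.*

*Proof.* **Step 1: a matrix coefficient.** Fix any $k$. Let $\sigma$ be the positive half-turn from $z$ to $-z$. Put $\Phi=F_1^*(-z)(T_\sigma^\circ)^{-1}$, and define a linear form on $\mathcal H_k$ by

$$
t_z(b)=\Phi\,\rho_z(b)\,F_1(z).
$$

Let $b=b(g,\varphi)$ and $x=e^{i\varphi}gz$. By the homotopy above, $b$ is represented by $\sigma$, then the segment $[-z,x]$, then rotation through $-\varphi$. The segment lies in $U(-z)$, and the last arc lies in $U(gz)$. Since $gF_1(z)=F_g(gz)$, we obtain

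$$
t_z(b)=\eta(b)\,F_1^*(x)F_g(x).
$$

The product of a row solution and a column solution is locally constant. By (3),

$$
F_1^*(x)F_g(x)=F_1^*(rx)F_g(rx)=e^{r\langle x,z-gz\rangle}\big([1]^*[g]+o(1)\big).
$$

Letting $r\to\infty$ gives

$$
t_z(1)=1,\qquad t_z(\boldsymbol\pi)=\eta(\boldsymbol\pi)=\pm\prod_{H,j}u_{H,j},\tag{6}
$$

and

$$
t_z(b(g,\varphi))=0\quad\text{whenever}\quad\operatorname{Re}\langle e^{i\varphi}gz,z-gz\rangle<0.\tag{7}
$$

At $\varphi=0$, this real part is $-\frac12|z-gz|^2$. Hence $t_z(b_g)=t_z(b_g')=0$ for $g\ne1$.

**Step 2: the basis.** Choose a small $\varphi>0$ such that $y=-e^{-i\varphi}z$ lies in $U(gz)\cap U(-gz)$ for all $g$. Let $\sigma_0$ be the arc from $z$ to $y$ used to define the $b_g$. Then

$$
\rho_z(b_g)F_1(z)=\eta(b_g)\,T_{\sigma_0}^\circ F_g(y).
$$

By (3), the vectors $F_g(ry)$ are independent for large $r$. They solve the same linear equation along the ray, so they are independent at $r=1$. Since $\dim\mathcal H_k=|W|$, the $b_g$ form a basis of $\mathcal H_k$. Moreover, $a\mapsto\rho_z(a)F_1(z)$ is a bijection $\mathcal H_k\to E$.

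Let $\Delta\in R$ be the determinant expressing the $b_g$ in some $R$-basis of $\mathcal H$. Since $k$ was arbitrary, $\Delta$ has no zero on the complex parameter torus. It is therefore an integer times a monomial.

Let $\mathcal O=\mathbb Z[\mathbf e(1/|W|)]$. At $k=0$, both families specialize to bases of $\mathcal OW$. So the integer is a unit of $\mathcal O$, and hence is $\pm1$. Thus the $b_g$ form an $R$-basis.

Let $\tau_z$ be the coefficient of $b_1$. By Step 1, it specializes to $t_z$ for every $k$. So (6) and (7) hold for $\tau_z$. Property (T2) is immediate.

**Step 3: the trace property.** Keep $\varphi$ fixed, and move $z$ to a nearby point $z'$ along a segment. Under the resulting identification of braid groups, $b_g$ corresponds to the braid $b(g,\varphi)$ based at $z'$. For $g\neq1$, the strict inequality in (7) persists at $z'$. Thus $\tau_z$ and $\tau_{z'}$ agree on a basis.

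It follows that change of base point along any path preserves these forms. By construction, translation by $f\in W$ also carries $\tau_z$ to $\tau_{fz}$.

Conjugation by a braid $(f,\gamma)$ is change of base point along $\gamma$, followed by translation by $f^{-1}$. Hence $\tau_z$ is invariant under conjugation by $B$, and so it is a trace.

**Step 4: nondegeneracy.** For $g\in W$, consider the braid $b$ over $g^{-1}$ that follows $\sigma$, then $[-z,g^{-1}y]$, then the reverse of $g^{-1}\sigma_0$. We have

$$
\Phi\rho_z(b)=\eta(b)\,F_g^*(y)(T_{\sigma_0}^\circ)^{-1}.
$$

By (3), these rows span $E^*$. If $a\in\mathcal H_k$ satisfies $t_z(ba)=0$ for all $b$, then $\rho_z(a)F_1(z)=0$. By Step 2, $a=0$.

Thus $\det(\tau_z(b_fb_g))\in R$ has no zero on the torus. It equals $\pm1$ at $k=0$, so it is a unit. This proves (T1).

**Step 5: duality.** Inverting braids and parameters defines a semilinear anti-automorphism of $\mathcal H$. So $b\mapsto\tau_z(b^{-1}\boldsymbol\pi)^\vee$ extends to an $R$-linear form on $\mathcal H$. By (5) and Step 1, it vanishes on $b_g$ for $g\ne1$. Therefore

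$$
\tau_z(b^{-1}\boldsymbol\pi)^\vee=\tau_z(\boldsymbol\pi)^\vee\,\tau_z(b).
$$

Replace $b$ by $b^{-1}$ and apply $\vee$. Since $\tau_z(\boldsymbol\pi)$ is a unit by (6), this gives (T3). ∎

## 5. Proofs of Theorems A and B

In this section $k$ is small, and $T_\gamma\in\mathbb CW$ denotes transport for $\omega$. Let $\mathsf t=\sum_\chi\chi/S_\chi$, a linear form on $\mathbb CW$. By (2),

$$
\tau=\mathsf t\circ\rho_0,\qquad Z_w(x)=\mathsf t\big(w\,\mathbf e(xA)\big).\tag{8}
$$

The form $\mathsf t$ does not depend on the base point. Indeed, changing the base point preserves $\tau$ and conjugates $\rho_0$ inside $\mathbb CW$.

### Proof of Theorem A

Put $\zeta=\mathbf e(\theta)$, and suppose $wv=\zeta v$ with $v\ne0$. We first show that $Z_w(\theta)=0$.

Let $W_v$ be the stabilizer of $v$. Every $g$ in the coset $W_vw$ satisfies $gv=\zeta v$. In particular, $g\ne1$.

Choose $y\in V^\circ$, and use the base point $z_\epsilon=v+\epsilon y$ for small $\epsilon>0$. For $g\in W_vw$, consider the ratio $\alpha_H(gz_\epsilon)/\alpha_H(z_\epsilon)$. If $v\in H$, it is independent of $\epsilon$. If $v\notin H$, it tends to $\zeta\ne1$.

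We can therefore fix $0<\varphi_0<\min(\pi,2\pi(1-\theta))$ such that (4) holds for all $0<\varphi\le\varphi_0$, all $g\in W_vw$, and all small $\epsilon$. For these $g$ and $\epsilon$, we have $b_g=b(g,\varphi_0)$.

The path defining this braid has the form

$$
\gamma_\epsilon(s)=\lambda(s)v+\epsilon\,y_g(s),
$$

where $\lambda$ and $y_g$ do not depend on $\epsilon$. The scalar path $\lambda$ follows the unit circle from $1$ to $e^{i(\pi-\varphi_0)}$, then the chord to $\zeta$. Since $|2\pi\theta-(\pi-\varphi_0)|<\pi$, it avoids $0$ and $\int d\log\lambda=2\pi i\theta$.

As $\epsilon\to0$, the form $\gamma_\epsilon^*\omega$ converges uniformly to

$$
A\,d\log\lambda+\sum_{H\ni v}a_H\,d\log\big(\alpha_H(y_g)/\lambda\big).
$$

The first term is central. The second takes values in $\mathbb CW_v$ and vanishes at $k=0$. Hence

$$
T_{\gamma_\epsilon}\to\mathbf e(\theta A)\,m_g,
$$

where $m_g\in\mathbb CW_v$ is holomorphic in $k$ and equals $1$ at $k=0$.

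By Theorem 4 and (8), $\mathsf t(T_{\gamma_\epsilon}g)=\tau(b_g)=0$ for every small $\epsilon$. In the limit,

$$
\mathsf t\big(\mathbf e(\theta A)\,m_gg\big)=0\qquad(g\in W_vw).
$$

The elements $m_gg$ lie in the linear span of $W_vw$. They form a basis of it at $k=0$, hence for small $k$. So $w$ is a linear combination of them, and $Z_w(\theta)=0$.

Now let $j<\dim\ker(w-\zeta)$. By (8),

$$
Z_w^{(j)}(\theta)=(2\pi i)^j\,\mathsf t\big(wA^j\,\mathbf e(\theta A)\big).
$$

The element $wA^j$ is a linear combination of elements $w'=wg_1\cdots g_j$ with $g_i\in W_{H_i}$. Such a $w'$ acts by $\zeta$ on the nonzero space $\ker(w-\zeta)\cap H_1\cap\dots\cap H_j$. Thus $Z_{w'}(\theta)=0$ by the first part, and so $Z_w^{(j)}(\theta)=0$. ∎

### Proof of Theorem B

Let $\beta^d=\boldsymbol\pi^m$ and $\nu=m/d$. We recall the argument behind [BM, Prop. 4.18]. Since $\rho_0(\boldsymbol\pi)=\mathbf e(A)$, the element $\rho_0(\beta)\mathbf e(-\nu A)$ has $d$th power $1$. Its value under $\chi$ lies in a finite set and is continuous in $k$, so it equals $\chi(w)$. Hence $\chi_k(\beta)=\chi(w)\mathbf e(\nu c_\chi)$, and

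$$
\tau(\beta)=Z_w(\nu).\tag{9}
$$

At $k=0$, the matrix $M$ is the character table, which is invertible. We have $Z_1(0)=\tau(1)=1$. For $i>1$, Theorem A gives $Z_{w_i}(\theta_i)=0$. Together these say

$$
M\,(1/S_\chi)_\chi=(1,0,\dots,0)^{\mathsf T}.
$$

This proves the formula for the Schur elements. Expanding $\det M[w,\nu]$ along its first row gives $Z_w(\nu)\det M$. Now apply (9). ∎

**Example.** For $\mathfrak S_3$ with one parameter, the values $\mathbf e(c_\chi)$ are $q^6,q^3,1$. The three unknowns $x_i=1/S_{\chi_i}$ satisfy

$$
x_1+2x_2+x_3=1,\qquad q^3x_1-x_3=0,\qquad q^2x_1-qx_2+x_3=0.
$$

The solution is the familiar $(1,\ q+q^2,\ q^3)/P_W$.

## 6. Proofs of Theorems C and D

### Proof of Theorem C

In the one-parameter specialization, $A=\kappa\sum_H\sum_{g\in W_H}g$. If $V_\chi$ affords $\chi$, it follows that $c_\chi=\kappa(nh-h_\chi)$, where

$$
h_\chi=\frac1{\chi(1)}\sum_He_H\operatorname{codim}V_\chi^{W_H}.\tag{10}
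$$

The rational number $nh-h_\chi$ is an eigenvalue of an element of $\mathbb ZW$, so it is an integer. Also $0\le h_\chi\le nh$, and $h_\chi=0$ only for the trivial character.

The deformed trivial character sends every braid reflection to $q$, and it sends $\boldsymbol\pi$ to $q^{nh}$. Since $\beta^d=\boldsymbol\pi$, the number $\ell=nh/d$ is an integer.

**(a)** Let $w$ be the image of $\beta$. Put

$$
C_m=\sum_{h_\chi=m}\chi(w^{-p})\,\frac{P_W}{S_\chi}.
$$

Since $W$ is spetsial, $C_m\in\mathbb C[q]$ and $C_0=1$. By definition,

$$
Z_{w^{-p}}(x)=\frac{q^{nhx}}{P_W}\sum_{m=0}^{nh}C_m\,q^{-mx}.\tag{11}
$$

We claim that $C_m=0$ unless $d\mid m$. For every $p'\equiv p\pmod d$, equation (9) gives

$$
Z_{w^{-p}}(-p'/d)=\tau_q(\beta^{-p'})\in\mathbb C[q^{\pm1}].
$$

Thus $\sum_mC_mq^{mp'/d}\in\mathbb C(q)$. The functions $q^{j/d}$, for $0\le j<d$, are independent over $\mathbb C(q)$. Since $p'$ is coprime to $d$, we get $\sum_{d\nmid m}C_mq^{mp'/d}=0$. The polynomial $\sum_{d\nmid m}C_mY^m$ therefore has infinitely many roots $Y=q^{p'/d}$. This proves the claim.

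Put $\Gamma(X)=\sum_{j=0}^{\ell}C_{jd}X^j$. Then (11) becomes

$$
Z_{w^{-p}}(x)=q^{nhx}\,\Gamma(q^{-dx})/P_W.\tag{12}
$$

By Springer's theorem [S, Thm. 4.2], the eigenvalues of $w$ are $\mathbf e((1-d_i)/d)$. Hence those of $w^{-p}$ are $\mathbf e(r_i/d)$.

For $\kappa\ne0$, the map $x\mapsto q^{-dx}$ has nonzero derivative. So Theorem A shows that the $q^{-r_i}$, for $i\in I$, are roots of $\Gamma$, counted with multiplicity. Hence

$$
\Gamma(X)=K(X)\prod_{i\in I}(1-q^{r_i}X),
$$

with $K(0)=1$ and $\deg K\le\ell-|I|$. The product is invertible in $\mathbb C[q][[X]]$, so $K$ has coefficients in $\mathbb C[q]$. Setting $x=-p/d$ in (12) proves (a).

**(b)** If $d=h$, then $\ell=n$. Since $0<d_i-1<h$ and $\gcd(p,h)=1$, no $r_i$ is zero. Thus $\deg K=0$ and $K=1$.

**(c)** The degrees of the four groups are $(4,6)$, $(8,12)$, $(6,9,12)$ and $(12,18,24,30)$. In each case $\ell=n+1$ and no $r_i$ is zero. So $\deg K\le1$.

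Each group has one orbit of hyperplanes and is generated by $n$ subgroups $W_H$. For $\chi\ne\mathbf 1$, the $n$ corresponding fixed spaces in $V_\chi$ have equal dimensions and zero intersection. Each therefore has codimension at least $\chi(1)/n$. By (10), $h_\chi\ge h>d$.

It follows that the coefficient $C_d$ of $X$ in $\Gamma$ is zero. This forces $K=1+X\sum_iq^{r_i}$. ∎

### Proof of Theorem D

Here $h=mn$. Write $Q_j=\mathbf e(j/m+k_j)$ and $q=\mathbf e(\kappa)$. Let $\psi(w)$ be the product of the nonzero entries of the monomial matrix $w$. Call $w$ *long* if its underlying permutation is an $n$-cycle. A long element has characteristic polynomial $X^n-\psi(w)$.

By the standard construction of the characters of a wreath product and the Murnaghan–Nakayama rule, the irreducible characters that do not vanish on long elements are

$$
\chi_{a,j}=\psi^j\otimes\chi^{(a+1,1^{n-1-a})},\qquad 0\le a<n,\quad 0\le j<m.
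$$

Their values on a long element $w$ are $(-1)^{n-1-a}\psi(w)^j$.

The coordinate hyperplanes contribute $mnk_j$ to $c_{\chi_{a,j}}$. The hook $(a+1,1^{n-1-a})$ has content sum $na-\binom n2$. So the other $m\binom n2$ hyperplanes, for which $a_H=\kappa(1+s_H)$, contribute $mna\kappa$. Thus $c_{\chi_{a,j}}=h(k_j+a\kappa)$.

For $b\in\mathbb Z$ and a long element $w$ with $\psi(w)=\mathbf e(b/m)$, we obtain

$$
Z_w(b/h)=f(b),\qquad\text{where}\quad f(b)=\sum_{a,j}\frac{(-1)^{n-1-a}(q^aQ_j)^b}{S_{\chi_{a,j}}}.
$$

Such a $w$ has eigenvalue $\mathbf e(b/h)$. By Theorem A, $f(b)=0$ for $0<b<h$.

Consider the rational function

$$
\Psi(X)=\sum_{p\ge0}f(-p)X^p=\sum_{a,j}\frac{(-1)^{n-1-a}}{S_{\chi_{a,j}}}\cdot\frac1{1-X/(q^aQ_j)}.
$$

Its expansion at infinity is $-\sum_{b\ge1}f(b)X^{-b}=O(X^{-h})$. Its common denominator has degree $h$, so its numerator is constant:

$$
\Psi(X)=f(0)\prod_{a,j}\big(1-X/(q^aQ_j)\big)^{-1}.
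$$

To find $f(0)$, compare residues at $X=q^{n-1}Q_0$, the pole belonging to the trivial character. Its Schur element is [CJ, Thm. 3.2]

$$
S_{\mathbf 1}=\prod_{a=1}^n[a]_q\cdot\prod_{j=1}^{m-1}\prod_{a=0}^{n-1}(1-q^aQ_0/Q_j).
$$

The comparison gives

$$
f(0)=\frac{\prod_{a=1}^{n-1}(1-q^a)}{\prod_{a=1}^n[a]_q}=\frac{(1-q)^{n-1}}{[n]_q}.
$$

Finally, the image $c$ of $\mathbf c$ has the eigenvalue $\mathbf e(1/h)$, of order $mn$. So $c$ is long and $\psi(c)=\mathbf e(1/m)$. If $\gcd(p,n)=1$, then $c^{-p}$ is long and $\psi(c^{-p})=\mathbf e(-p/m)$. By (9), $\tau(\mathbf c^{-p})=f(-p)=[X^p]\Psi$. ∎
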